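# The Approximation Threshold of Convex Quadratic Optimization with Indicators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how well convex quadratic problems with indicator variables, equivalently $\ell_0$-penalized least squares, can be approximated in polynomial time when the Hessian has condition number at most $\kappa$. The answer is a constant $\alpha(\kappa)$, given by a variational formula, with $\frac{1+\sqrt\kappa}{2\sqrt2}\le\alpha(\kappa)\le\frac{1+\sqrt\kappa}{2}$. A randomized rounding of the standard semidefinite relaxation attains every ratio above $\alpha(\kappa)$. Every smaller ratio is NP-hard, even when the support graph has bounded degree. The same reduction shows that it is NP-hard to match the best $k$-sparse least-squares fit with $\beta k$ variables for any $\beta<\kappa/2$. This proves a conjecture of Axiotis and Sviridenko assuming only $\mathrm P\ne\mathrm{NP}$. On support graphs of subexponential volume growth, in contrast, there is an approximation scheme.

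## 1 Introduction

Given a positive definite matrix $Q\in\mathbb Q^{n\times n}$, a vector $a\in\mathbb Q^n$ and positive penalties $\lambda\in\mathbb Q^n$, we study the mixed-integer quadratic program

$$
\min_{x\in\mathbb R^n,\ z\in\{0,1\}^n}\ (x-a)^\top Q(x-a)+\lambda^\top z\qquad\text{s.t.}\quad x_i(1-z_i)=0,\quad i=1,\dots,n. \tag{1}
$$

The variable $z_i$ charges $\lambda_i$ for allowing $x_i$ to be nonzero. Up to scaling and an additive constant, this is the problem of Bhathena, Fattahi, Gómez and Küçükyavuz [1]. Our constant is the one that arises in sparse regression. If $Q=A^\top A$ and $a$ is the least-squares estimate, then $\|Ax-y\|^2+\lambda^\top z$ equals the objective of (1) plus the nonnegative residual $\|Aa-y\|^2$. Approximation guarantees for (1) therefore carry over to penalized regression.

The algorithm of [1] solves (1) exactly in linear time under four hypotheses: bounded condition number, bounded treewidth, polynomial volume growth, and a margin condition. Outside such structured classes, the main tool is convex relaxation, and successively stronger relaxations have been proposed for two decades. This paper asks what conditioning alone guarantees, and whether stronger relaxations can improve that guarantee.

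### 1.1 An overview of our contributions

Our main result, Theorem 1, identifies the best polynomial-time approximation ratio $\alpha(\kappa)$ for every $\kappa>1$. It is attained by solving the Shor relaxation, drawing a rescaled Gaussian sample from its solution, and taking one hard-thresholded gradient step. Unless $\mathrm P=\mathrm{NP}$, no polynomial-time computable lower bound has a smaller worst-case gap than this relaxation. The cheaper perspective relaxation gives the ratio $(1+\sqrt\kappa)/2$, which is within a factor $\sqrt2$ of optimal.

The upper and lower bounds meet because they reduce to the same scalar comparison. After a gradient step, each coordinate pays a truncated quadratic. The relaxation may evaluate this cost on a two-point distribution, whereas the rounding evaluates it on a Gaussian one. Our hard instances realize the two-point distribution when a given formula is satisfiable. When the formula is far from satisfiable, they force nearly Gaussian behavior.

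Theorem 2 treats best subset selection. It shows that the known dependence on $\kappa$ is optimal up to constant factors, both for the number of selected variables and for the explained variance.

The hard instances have bounded degree, so sparsity of $Q$ does not by itself improve the threshold. Slow volume growth does: Proposition 4 gives an approximation scheme with no treewidth or margin hypothesis.

### 1.2 Related work

**Methods based on convex relaxation.** The perspective reformulation is developed in [2, 3]. Dong, Chen and Linderoth [4] showed that its best version is the semidefinite relaxation used here, and proposed a Gaussian rounding heuristic for it. Stronger formulations include the rank-one convexifications of [5]. Rounding and greedy methods for the ridge-regularized problem are analyzed in [6, 7]. We know of no earlier guarantee for (1) with a matching hardness result.

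**Methods for structured $Q$.** Problem (1) is polynomial on trees [8], and on graphs of bounded treewidth under the hypotheses of [1]. Decision diagrams give exact and approximate formulations for several structured classes [9]. Fattahi and Gómez [10] report that exact solution is NP-hard at bandwidth two, and construct convexifications of banded problems that are exact with high probability.

**Hardness of sparse regression.** Strong inapproximability is known when the conditioning is unrestricted [11, 12]. For best subset selection, Das and Kempe [13] bound the ratio of greedy selection in terms of eigenvalues. Axiotis and Sviridenko [14] match the best $k$-sparse error with $O(\kappa k)$ variables, where $\kappa$ is a restricted condition number. They conjectured that $O(\kappa^{1-\delta}k)$ is impossible in polynomial time for every $\delta>0$. Lin, Mirrokni and Woodruff [15] derived this from a form of the Small-Set Expansion Hypothesis. Theorem 2 removes that hypothesis and gives a bound linear in the full condition number.

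**Optimal inapproximability.** Raghavendra [16] showed that semidefinite rounding is optimal for constraint satisfaction under the Unique Games Conjecture. Our reduction follows a different line, due to Guruswami, Raghavendra, Saket and Wu [17] and to Briët, Regev and Saket [18]. They encode Khot's smooth label cover [19] in a subspace of linear functions and apply a central limit theorem. Lemma 5 is a robust form of their decoding argument. Lemma 3 is the usual majorization behind iterative hard thresholding [20]. What is new here is the formula for $\alpha(\kappa)$, the rounding analysis that attains it, and the gadgets that match it.

### 1.3 Outline and overview

Section 2 defines $\alpha(\kappa)$ and collects background. Section 3 analyzes the rounding algorithm. Section 4 gives the reduction and proves Theorem 1. Section 5 treats best subset selection, Section 6 treats graphs of slow growth, and Section 7 concludes. Two auxiliary proofs are in Appendix A.

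## 2 Preliminaries and background

Write
$$F(x)=(x-a)^\top Q(x-a)+\sum_i\lambda_i\mathbb 1[x_i\ne0],$$
and let $F^\star$ be its minimum. The *support graph* of $Q$ joins $i\neq j$ when $Q_{ij}\ne0$. The symbol $g$ denotes a standard normal variable. Throughout, $\kappa>1$ is rational and
$$\gamma:=\frac1{\kappa-1}.$$

An instance is *$\kappa$-conditioned* if $\kappa^{-1}I\preceq Q\preceq I$. Any instance of condition number at most $\kappa$ takes this form after $Q$ and $\lambda$ are divided by the largest eigenvalue of $Q$. If that eigenvalue is irrational, we divide by a close rational upper bound and mix in a small multiple of $I$. This changes $F$ by a factor arbitrarily close to one.

For a $\kappa$-conditioned instance, minimizing coordinatewise gives
$$\kappa^{-1}\sum_i\min\{\lambda_i,a_i^2\}\le F^\star\le\sum_i\min\{\lambda_i,a_i^2\}. \tag{2}$$
We assume $a\ne0$, so that $F^\star>0$.

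### 2.1 The threshold

A *type* is a pair $(\mu,\tau)\in\mathbb R\times[0,\infty)$. For a type and $t\ge0$, define

$$
\begin{aligned}
\ell(\mu,\tau)&:=\min_{0\le p\le1}\Big\{p+\big(|\mu|\sqrt{1-p}-\tau\sqrt p\big)^2\Big\},\\
D(\mu,\tau)&:=\gamma\tau^2+\ell(\mu,\tau),\\
G_t(\mu,\tau)&:=\gamma t^2\tau^2+\mathbb E\min\{1,(\mu+t\tau g)^2\}.
\end{aligned}
$$

Explicitly, $\ell(\mu,\tau)$ is the smaller root of $X^2-(1+\mu^2+\tau^2)X+\mu^2$. In particular, $\ell(0,\tau)=0$ and $\ell(\mu,0)=\min\{1,\mu^2\}$.

**Definition 1 (Threshold).** Let $\nu$ range over finitely supported nonnegative measures on types with $\int D\,d\nu>0$. Set
$$\alpha(\kappa):=\sup_\nu\ \inf_{t\ge0}\ \frac{\int G_t\,d\nu}{\int D\,d\nu}.$$

The next lemma is proved in Appendix A.1.

**Lemma 1.** The following hold.

(a) For all $\mu\in\mathbb R$ and $p\in[0,1]$,
$$p+\frac{\mu^2(1-p)}{1+(\kappa-1)p}\ge\frac{2\min\{1,\mu^2\}}{1+\sqrt\kappa}.$$

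(b) If $\mu^2\le1/2$, then $\inf_tG_t(\mu,\tau)=\mu^2$ for every $\tau$.

(c) We have $\alpha(\kappa)>1$ and $\frac{1+\sqrt\kappa}{2\sqrt2}\le\alpha(\kappa)\le\frac{1+\sqrt\kappa}2$.

### 2.2 Smooth label cover and normal approximation

A *label cover instance* is a biregular bipartite graph with sides $V$ and $W$. Vertices of $V$ take labels in $[R]$, and each $b\in W$ has its own label set. Each edge $(v,b)$ carries a map $\pi_{vb}$ from $[R]$ to the labels of $b$. A labeling satisfies the edge if $\pi_{vb}$ sends the label of $v$ to the label of $b$. The *value* of the instance is the largest fraction of edges that one labeling satisfies.

The following lemma is due to Khot [19]. Appendix A.2 recalls the construction, because we also need its degree bound.

**Lemma 2.** For every $\zeta>0$ there is an integer $K$ such that, for every $\sigma>0$, it is NP-hard to distinguish value $1$ from value at most $\zeta$ on instances with these properties:

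1. Every label has at most $K$ preimages under each $\pi_{vb}$.
2. For all $v\in V$ and $i\ne i'$ in $[R]$, at most a $\sigma$ fraction of the neighbors $b$ of $v$ have $\pi_{vb}(i)=\pi_{vb}(i')$.
3. The degrees and label sets have size bounded in terms of $\zeta$ and $\sigma$.

We also use the central limit theorem in Wasserstein distance [21, Chapter 3]. If $X_i$ are independent centered variables of total variance $s^2>0$ and $h$ is $1$-Lipschitz, then
$$\Big|\mathbb E\,h\Big(\sum_iX_i\Big)-\mathbb E\,h(sg)\Big|\le\frac3{s^2}\sum_i\mathbb E|X_i|^3\le3\max_i\|X_i\|_\infty. \tag{3}$$

## 3 Rounding the semidefinite relaxation

Fix a $\kappa$-conditioned instance. The relaxation of [4] is

$$
\begin{aligned}
S^\star:=\min_{m,X,z}\quad&\langle Q,X\rangle-2a^\top Qm+a^\top Qa+\lambda^\top z\\
\text{s.t.}\quad&X\succeq mm^\top,\qquad m_i^2\le z_iX_{ii},\qquad 0\le z_i\le1\quad(i=1,\dots,n).
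\end{aligned}\tag{SDP}
$$

Taking $(m,X)=(x,xx^\top)$ shows that $S^\star\le F^\star$. Put
$$P:=I-Q,\qquad N:=PQ-\gamma P^2=\gamma P(\kappa Q-I).$$
The factors $P$ and $\kappa Q-I$ commute and are positive semidefinite, so $N\succeq0$.

For $x\in\mathbb R^n$, define the gradient step and its thresholded version by
$$y(x):=a+P(x-a)=x-Q(x-a),\qquad T(x)_i:=y_i(x)\,\mathbb 1[y_i(x)^2>\lambda_i].$$

**Lemma 3.** Let $u=x-a$ and $y=y(x)$. Then
$$u^\top Qu=\|x-y\|^2+u^\top PQu, \tag{4}$$
$$F(T(x))\le H(x):=u^\top PQu+\sum_i\min\{\lambda_i,y_i^2\}. \tag{5}$$

*Proof.* Identity (4) follows from $x-y=Qu$ and $Q=Q^2+PQ$. For any $x'$, put $u'=x'-a$. Since $(u'-u)^\top P(u'-u)\ge0$,
$$u'^\top Qu'=\|u'\|^2-u'^\top Pu'\le\|u'\|^2-2u'^\top Pu+u^\top Pu=\|x'-y\|^2+u^\top PQu.$$
For $x'=T(x)$ we have $(x_i'-y_i)^2+\lambda_i\mathbb 1[x_i'\neq 0]=\min\{\lambda_i,y_i^2\}$, which gives (5). ∎

Now fix a feasible point $(m,X,z)$ of (SDP) with objective value $S$, and let $\Sigma=X-mm^\top$. Define
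$$\mu_i:=\frac{y_i(m)}{\sqrt{\lambda_i}},\qquad\tau_i:=\sqrt{\frac{(P\Sigma P)_{ii}}{\lambda_i}},\qquad C_0:=(m-a)^\top PQ(m-a),\qquad C_1:=\langle N,\Sigma\rangle.$$
Both $C_0$ and $C_1$ are nonnegative. The next lemma expresses the rounded cost and the relaxed cost through the same types.

**Lemma 4.** If $x\sim\mathcal N(m,t^2\Sigma)$, then
$$\mathbb E\,H(x)=\Phi(t):=C_0+C_1t^2+\sum_i\lambda_iG_t(\mu_i,\tau_i).$$
Moreover,
$$S\ge C_0+C_1+\sum_i\lambda_iD(\mu_i,\tau_i).$$

*Proof.* The variable $y_i(x)/\sqrt{\lambda_i}$ has the law of $\mu_i+t\tau_ig$. Since $PQ=N+\gamma P^2$,
$$\mathbb E\,u^\top PQu=C_0+t^2\Big(C_1+\gamma\sum_i\lambda_i\tau_i^2\Big).$$
This proves the first claim.

For the second, take $t=1$, so that $S=\mathbb E\,u^\top Qu+\lambda^\top z$. By (4), it suffices to prove
$$\mathbb E(x_i-y_i(x))^2+\lambda_iz_i\ge\lambda_i\,\ell(\mu_i,\tau_i). \tag{6}$$
Drop the index $i$. Let $m'$ and $s'$ be the mean and standard deviation of $x_i/\sqrt{\lambda_i}$. The constraint $m_i^2\le z_iX_{ii}$ says that $|m'|\sqrt{1-z}\le s'\sqrt z$. By Cauchy–Schwarz, applied twice,

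$$
\begin{aligned}
\sqrt{\mathbb E(x_i-y_i(x))^2/\lambda_i}&\ge\sqrt{(m'-\mu)^2+(s'-\tau)^2}\\
&\ge(|\mu|-|m'|)\sqrt{1-z}+(s'-\tau)\sqrt z\\
&\ge|\mu|\sqrt{1-z}-\tau\sqrt z .
\end{aligned}
$$

If the last expression is nonnegative, then (6) follows by taking $p=z$ in the definition of $\ell$. Otherwise $|\mu|\sqrt{1-p}-\tau\sqrt p$ vanishes at some $p\le z$. In that case $\ell\le p\le z$, and (6) again holds. ∎

The algorithm searches over the single scalar $t$.

> **Algorithm 1 (Scaled Gaussian rounding).**
> **Input:** a $\kappa$-conditioned instance and $\delta\in(0,1)$.
> 1. Compute a feasible point $(m,X,z)$ of (SDP) of value $S\le(1+\delta)S^\star$.
> 2. For each multiple $t$ of $\delta/\kappa$ in $[0,2\kappa/\delta]$, draw $\lceil4/\delta\rceil$ independent samples $x\sim\mathcal N(m,t^2(X-mm^\top))$ and compute $T(x)$ for each.
> 3. Return the computed vector $T(x)$ of least cost.

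**Proposition 1.** We have $F^\star\le\alpha(\kappa)S^\star$. With probability at least $2/3$, Algorithm 1 returns a solution of cost at most $(1+O(\delta))\alpha(\kappa)S^\star$. Its running time is polynomial in the input length, $\kappa$ and $1/\delta$.

*Proof.* Write $\alpha=\alpha(\kappa)$.

**Choice of $t$.** Let $\nu$ put mass $\lambda_i$ on each $(\mu_i,\tau_i)$, and additional mass $(C_1+\delta S)/\gamma$ on $(0,1)$. We have $D(0,1)=\gamma$ and $G_t(0,1)\ge\gamma t^2$. Thus $\int G_t\,d\nu$ is continuous and coercive in $t$, so it attains its infimum. By Definition 1 and Lemma 4, some $t$ satisfies
$$\Phi(t)-C_0+\delta St^2\le\int G_t\,d\nu\le\alpha\int D\,d\nu\le\alpha(S-C_0+\delta S).$$
Since $1\le\alpha\le\kappa$, it follows that
$$\Phi(t)\le(1+\delta)\alpha S\qquad\text{and}\qquad t^2\le2\kappa/\delta.$$
By (5), $F^\star\le\Phi(t)$. Letting $\delta\to0$ gives $F^\star\le\alpha S^\star$.

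**Discretization and sampling.** The number $\sqrt{\Phi(t)}$ is the $L^2$ norm of the random vector with entries
$$\sqrt{C_0},\qquad t\sqrt{C_1},\qquad t\tau_i\sqrt{\gamma\lambda_i},\qquad\sqrt{\lambda_i}\min\{1,|\mu_i+t\tau_ig|\}.$$
Hence it is Lipschitz in $t$ with constant
$$\Big(C_1+(1+\gamma)\sum_i\lambda_i\tau_i^2\Big)^{1/2}\le\sqrt{\kappa S}.$$
Here we used $1+\gamma=\kappa\gamma$ and Lemma 4. Some grid point $t'$ therefore has $\Phi(t')\le(1+\delta)^3\alpha S$. By Markov's inequality, each sample at $t'$ has cost at most $(1+\delta)^4\alpha S$ with probability at least $\delta/2$. All these samples fail with probability at most $e^{-2}$.

**Precision.** The program (SDP) is strictly feasible, and its sublevel sets have explicit bounds because $Q\succeq I/\kappa$. By (2), $S^\star\ge F^\star/\alpha$ is at least an inverse exponential in the input length. So Step 1 takes polynomial time by the ellipsoid method.

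The function $\sqrt H$ is $1$-Lipschitz, because $PQ+P^2=P\preceq I$. It therefore suffices to generate each Gaussian vector with $L^2$ error at most $\delta\sqrt S$, which requires polynomially many bits. ∎

Without sampling, the perspective relaxation already gives the upper bound of Lemma 1(c).

**Proposition 2.** For $m\in\mathbb R^n$ and $z\in[0,1]^n$, let
$$S_{\rm p}=(m-a)^\top Q(m-a)+\sum_i\Big(\frac{m_i^2(1-z_i)}{\kappa z_i}+\lambda_iz_i\Big)$$
be the objective of the perspective relaxation that extracts the diagonal $I/\kappa$. As usual, $m_i=0$ and the fraction is zero when $z_i=0$. Then $F(T(m))\le\frac{1+\sqrt\kappa}2S_{\rm p}$.

*Proof.* Let $y=y(m)$. Minimizing over $m_i$ shows that
$$(m_i-y_i)^2+\frac{m_i^2(1-z_i)}{\kappa z_i}\ge\frac{y_i^2(1-z_i)}{1+(\kappa-1)z_i}.$$
By (4) and Lemma 1(a), $S_{\rm p}\ge\frac2{1+\sqrt\kappa}H(m)$. Now apply (5). ∎

## 4 Hardness on graphs of bounded degree

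### 4.1 The construction

**Definition 2 (Gadget).** A *gadget* consists of a finite set $\Omega$ with the uniform distribution, rationals $\mu_1,\dots,\mu_q$, and centered functions $\xi_1,\dots,\xi_q:\Omega\to\mathbb Q$, not all zero. With $\tau_j^2=\mathbb E\xi_j^2$ and $\bar\tau^2=\frac1q\sum_j\tau_j^2$, define
$$D^\sharp:=\gamma\bar\tau^2+\frac1q\sum_j\mathbb E\min\{1,(\mu_j+\xi_j)^2\},\qquad G^\sharp:=\inf_{t\ge0}\frac1q\sum_jG_t(\mu_j,\tau_j).$$

Taking $t=0$ shows that $G^\sharp\le1$.

Fix a gadget and $\varepsilon\in(0,1)$. Choose positive constants in the following order:

1. $\Lambda$ with $\gamma\bar\tau^2\Lambda^2\ge1$, and $\eta$ with $6\eta\max_j\|\xi_j\|_\infty\le\varepsilon$;
2. $\zeta<\varepsilon^2\eta^2/(128\Lambda^2)$, and the corresponding $K$ from Lemma 2;
3. $\sigma\le\frac12\big(\eta/(4K\Lambda)\big)^4$, and $\theta<1$ with $\theta\le\varepsilon^2\eta^2/(512K\Lambda^2)$;
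4. an integer $r$ with $\kappa(1-\theta)^r\le\varepsilon$.

Take a label cover instance from Lemma 2. We consider families $f=(f_v)_{v\in V}$ of vectors $f_v\in\mathbb R^R$, with norm $\|f\|^2=\mathbb E_v\|f_v\|^2$. Let $\pi_{vb}f_v$ be the vector whose entry at a label $l$ of $b$ is the sum of $f_v(i)$ over $i\in\pi_{vb}^{-1}(l)$. Define a self-adjoint operator $L$ by
$$\langle f,Lf\rangle=\frac1{4K}\,\mathbb E_{b,v,v'}\|\pi_{vb}f_v-\pi_{v'b}f_{v'}\|^2,$$
where $b\in W$ is uniform and $v,v'$ are independent uniform neighbors of $b$. Since $\|\pi_{vb}f_v\|^2\le K\|f_v\|^2$, we have $0\preceq L\preceq I$.

The variables of our instance of (1) are indexed by $(v,j,\omega)\in V\times[q]\times\Omega^R$. Let $n$ be their number. In this section the inner product on $\mathbb R^n$ is the average over coordinates. Define
$$(Mf)(v,j,\omega):=\sum_{i=1}^Rf_v(i)\,\xi_j(\omega_i).$$
The $\omega_i$ are independent and each $\xi_j$ is centered, so $M^*M=\bar\tau^2I$. The instance is
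$$Q:=I-\frac{1-1/\kappa}{\bar\tau^2}\,M(I-L)^rM^*,\qquad a(v,j,\omega):=\mu_j,\qquad\lambda:=\mathbf 1. \tag{7}$$

It is rational, $\kappa$-conditioned, and computable in polynomial time. Two variables interact only if their vertices are within distance $2r$ in the label cover graph. The support graph thus has degree bounded in terms of $\kappa$, $\varepsilon$ and the gadget.

### 4.2 Analysis of the reduction

Call $v$ *peaked* for $f$ if $\|f_v\|\le\Lambda$ and $\|f_v\|_\infty\ge\eta$.

**Lemma 5.** Suppose that the label cover value is at most $\zeta$. If $\|f\|\le\Lambda$ and $\langle f,Lf\rangle\le\theta\|f\|^2$, then fewer than an $\varepsilon$ fraction of the vertices in $V$ are peaked.

*Proof.* Suppose otherwise. For a peaked vertex $v$, let
$$I_v=\{i:|f_v(i)|\ge\eta/(4K)\},\qquad J_v=\{i:|f_v(i)|\ge\eta/4\}.$$
Then $|I_v|\le(4K\Lambda/\eta)^2$ and $1\le|J_v|\le16\Lambda^2/\eta^2$.

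Call an edge $(v,b)$ *clean* if $v$ is peaked and $\pi_{vb}$ is injective on $I_v$. By the choice of $\sigma$, at least half of the edges at each peaked vertex are clean. So at least an $\varepsilon/2$ fraction of all edges are clean. By Cauchy–Schwarz, both edges of a random triple $(b,v,v')$ are clean with probability at least $\varepsilon^2/4$. By Markov's inequality,
$$\Pr\big[\|\pi_{vb}f_v-\pi_{v'b}f_{v'}\|>\eta/4\big]\le\frac{64K\theta\Lambda^2}{\eta^2}\le\frac{\varepsilon^2}8 .$$
Hence, with probability at least $\varepsilon^2/8$, both edges are clean and the two projections are within distance $\eta/4$.

Fix such a triple. Let $i^*(v')$ index an entry of $f_{v'}$ of largest absolute value, and put $l=\pi_{v'b}(i^*(v'))$. The other preimages of $l$ lie outside $I_{v'}$ and contribute at most $\eta/4$ in total. Thus $|(\pi_{v'b}f_{v'})(l)|\ge3\eta/4$, and so $|(\pi_{vb}f_v)(l)|\ge\eta/2$.

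Among the preimages of $l$ under $\pi_{vb}$, those outside $I_v$ contribute at most $\eta/4$, and at most one lies in $I_v$. That one must exist and belong to $J_v$.

Now label each peaked $v$ uniformly from $J_v$, and label the other vertices of $V$ arbitrarily. Label each $b$ by $\pi_{v'b}(i^*(v'))$ for a uniform neighbor $v'$. The expected fraction of satisfied edges is at least
$$\frac{\varepsilon^2}8\cdot\frac{\eta^2}{16\Lambda^2}>\zeta,$$
a contradiction. ∎

**Proposition 3.** If the label cover value is $1$, then instance (7) has $F^\star\le nD^\sharp$. If the value is at most $\zeta$, then $F^\star\ge n(G^\sharp-3\varepsilon)$.

*Proof.* **Completeness.** Let $i(v)$ be the label of $v$ in a labeling that satisfies every edge. Let $f_v$ be the corresponding unit vector. Then $Lf=0$, so $w=Mf$ satisfies $Qw=w/\kappa$. Also $w(v,j,\omega)=\xi_j(\omega_{i(v)})$.

Apply (5) at $x=a+w/(1-1/\kappa)$. There $y(x)=a+w$ and $\langle u,PQu\rangle=\gamma\|w\|^2=\gamma\bar\tau^2$. Therefore $F(T(x))\le nD^\sharp$.

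**Soundness.** Let $\Pi$ project onto the span of the eigenvectors of $L$ with eigenvalue at most $\theta$. Put
$$Q_0:=I-\frac{1-1/\kappa}{\bar\tau^2}\,M\Pi M^*.$$
Since $(I-L)^r\preceq\Pi+(1-\theta)^rI$ and $I\preceq\kappa Q$, we have $Q_0\preceq(1+\varepsilon)Q$.

Fix any $x$, and set $u=x-a$ and $w=(I-Q_0)u$. Then $w=Mf$ for some $f$ in the range of $\Pi$, and so $\langle f,Lf\rangle\le\theta\|f\|^2$. The eigenvalues of $Q_0$ lie in $\{1/\kappa,1\}$. Thus (4), applied to $Q_0$, reads
$$\langle u,Q_0u\rangle=\|x-(a+w)\|^2+\gamma\|w\|^2.$$
For all reals $s$ and $y$ we have $(s-y)^2+\mathbb 1[s\ne0]\ge\min\{1,y^2\}$. Consequently,
$$(1+\varepsilon)\frac{F(x)}n\ge\mathbb E_v\Psi(f_v),$$
where
$$\Psi(h):=\gamma\bar\tau^2\|h\|^2+\frac1q\sum_j\mathbb E_\omega\min\Big\{1,\Big(\mu_j+\sum_ih(i)\xi_j(\omega_i)\Big)^2\Big\}.$$

If $\|f\|>\Lambda$, then $\mathbb E_v\Psi(f_v)\ge1\ge G^\sharp$. Assume instead that $\|f\|\le\Lambda$, and let $v$ be a vertex that is not peaked. There are two cases.

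- If $\|f_v\|>\Lambda$, then $\Psi(f_v)\ge1\ge G^\sharp$.
- If $\|f_v\|_\infty<\eta$, apply (3) to the $2$-Lipschitz function $s\mapsto\min\{1,(\mu_j+s)^2\}$. With $t=\|f_v\|$, this gives $\Psi(f_v)\ge\frac1q\sum_jG_t(\mu_j,\tau_j)-\varepsilon\ge G^\sharp-\varepsilon$.

By Lemma 5 and $\Psi\ge0$, we get $\mathbb E_v\Psi(f_v)\ge G^\sharp-2\varepsilon$. As $F\ge0$ and $G^\sharp\le1$, it follows that $F(x)/n\ge G^\sharp-3\varepsilon$. ∎

We can now prove the main theorem.

**Theorem 1.** Let $\kappa>1$ be rational and let $\varepsilon>0$.

(a) Every $\kappa$-conditioned instance satisfies $S^\star\le F^\star\le\alpha(\kappa)S^\star$. A randomized polynomial-time algorithm finds a solution of cost at most $(\alpha(\kappa)+\varepsilon)F^\star$.

(b) It is NP-hard to approximate $F^\star$ within a factor $\alpha(\kappa)-\varepsilon$ on $\kappa$-conditioned instances. This holds even when $\lambda=\mathbf 1$ and the support graph has degree bounded by a constant depending only on $\kappa$ and $\varepsilon$.

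*Proof.* Part (a) is Proposition 1.

For (b), Lemma 1(c) lets us assume $\alpha(\kappa)-\varepsilon>1$. Choose $\nu$ in Definition 1 whose ratio exceeds $\alpha(\kappa)-\varepsilon$. Some atom of $\nu$ has $\tau>0$, since $G_t(\mu,0)=D(\mu,0)$.

For an atom $(\mu,\tau)$ and an event $E$ of probability $p\in(0,1)$, let
$$\xi=\pm\frac{\tau\,(\mathbb 1_E-p)}{\sqrt{p(1-p)}},$$
with the sign of $\mu$ (either sign if $\mu=0$). This variable is centered and has variance $\tau^2$. Bounding the truncated square by $1$ on $E$ gives
$$\mathbb E\min\{1,(\mu+\xi)^2\}\le p+\big(|\mu|\sqrt{1-p}-\tau\sqrt p\big)^2 .$$
A suitable rational $p$ brings the right side arbitrarily close to $\ell(\mu,\tau)$.

Now perturb each $\mu$, each coefficient of $\mathbb 1_E-p$, and each weight of $\nu$ to a nearby rational. The infimum over $t$ changes continuously, because an atom with $\tau>0$ confines the minimizer to a bounded interval. Repeat atoms so that their weights are equal, and realize all the events on one finite uniform space.

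This yields a gadget with $G^\sharp>(\alpha(\kappa)-\varepsilon)D^\sharp$. Lemma 2 and Proposition 3, with a small enough error parameter, complete the proof. ∎

The theorem has two consequences for convexification.

- **Stronger relaxations.** Unless $\mathrm P=\mathrm{NP}$, no polynomial-time solvable strengthening of (SDP) has a smaller worst-case gap on $\kappa$-conditioned instances. Such a strengthening can of course be better on individual instances.
- **The perspective relaxation.** By Proposition 2 and Lemma 1(c), its ratio is within a factor $\sqrt2$ of the best possible. That ratio equals $1/(1-\rho)$, where $\rho=\frac{\sqrt\kappa-1}{\sqrt\kappa+1}$ is the decay rate that drives the analysis in [1].

## 5 Application: Best subset selection

Given a design matrix $A$, a response $y$ and an integer $k$, best subset selection minimizes $\|Ax-y\|^2$ subject to $\|x\|_0\le k$. Write $\mathcal R(x)=\|y\|^2-\|Ax-y\|^2$ for the explained sum of squares.

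**Theorem 2.** Let $\kappa>2$ be rational and let $1\le\beta<\kappa/2$. There is $\varepsilon>0$ such that both tasks below are NP-hard, even when $A^\top A$ is positive definite, has condition number at most $\kappa$, and has a support graph of bounded degree.

(a) Find $x$ with $\|x\|_0\le\beta k$ and $\|Ax-y\|^2\le\min_{\|x'\|_0\le k}\|Ax'-y\|^2+\varepsilon\|y\|^2$.

(b) Find $x$ with $\|x\|_0\le k$ and $\mathcal R(x)\ge\beta^{-1}\max_{\|x'\|_0\le k}\mathcal R(x')$.

*Proof.* Choose rationals $\mu$ and $p\in(0,1)$ such that $\mu^2\le1/2$ and
$$\beta':=\frac{\mu^2\kappa}{1+(\kappa-1)p}>\beta.$$
Set $\varepsilon=p(\beta'-\beta)/(4\beta)$. Use the gadget with $q=1$, $\mu_1=\mu$ and $\xi_1=\mathbb 1_E-p$, where $E\subset\Omega$ has probability $p$. By Lemma 1(b), $G^\sharp=\mu^2$. Construct (7) with an error parameter at most $\varepsilon/3$.

We can compute a rational $A$ with $A^\top A=Q$ in polynomial time. To do so, take an $LDL^\top$ factorization. Write each pivot $s/s'$ as $ss'/s'^2$, and expand $ss'$ in binary, noting that every power of two is a sum of at most two squares.

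Put $y=Aa$ and $k=pn$. Since $M^*a=0$, we have $Qa=a$ and $\|y\|^2=\mu^2n$.

Suppose that the label cover value is at most $\zeta$. Then Proposition 3 gives
$$\mathcal R(x)\le\|x\|_0+\varepsilon n\qquad\text{for all }x. \tag{8}$$

Suppose instead that a labeling $i(\cdot)$ satisfies every edge. For a scalar $h$, let $x(v,1,\omega)=h\,\mathbb 1_E(\omega_{i(v)})$, which has at most $k$ nonzeros. Then $x-a=hw+(hp-\mu)\mathbf 1$, with $w$ as in the completeness proof. The two terms are orthogonal eigenvectors of $Q$, so
$$\frac{\|Ax-y\|^2}n=\frac{h^2p(1-p)}\kappa+(hp-\mu)^2 .$$
The minimum over $h$ is $\mu^2(1-p)/(1+(\kappa-1)p)$. For that $h$, we have $\mathcal R(x)=\beta'k$.

In this second case, a solution of (a) has $\mathcal R(x)\ge\beta'k-\varepsilon n>\beta k+\varepsilon n$. A solution of (b) has $\mathcal R(x)\ge\beta'k/\beta>k+\varepsilon n$. Either is incompatible with (8), so either task distinguishes the two cases. ∎

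- **Sparsity.** Restricted condition numbers never exceed the full one. Taking $\kappa$ large in (a) therefore proves the conjecture of [14] if $\mathrm P\ne\mathrm{NP}$, and for randomized algorithms if $\mathrm{NP}\not\subseteq\mathrm{BPP}$.
- **Explained variance.** Part (b) is tight up to a factor of two. With $c=A^\top y$ and $I/\kappa\preceq A^\top A\preceq I$, a support $J$ explains between $\|c_J\|^2$ and $\kappa\|c_J\|^2$. Keeping the $k$ largest $|c_i|$ thus achieves the ratio $1/\kappa$.
- **Choice of normalization.** In these instances, $F(0)-F^\star$ is either at least $(\beta'-1)pn$ or at most $\varepsilon n$, and $\varepsilon$ can be made arbitrarily small. So for $\kappa>2$, no constant-factor approximation is possible if the objective is shifted to vanish at $x=0$, unless $\mathrm P=\mathrm{NP}$.

## 6 Graphs of slow volume growth

Bounded degree does not lower the threshold, but subexponential growth lowers it to one. The proof combines local search with the ball-growing argument of Awerbuch [22].

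**Proposition 4.** Fix $\kappa$ and a function $\varphi$ with $\varphi(r)^{1/r}\to1$. Consider $\kappa$-conditioned instances whose support graph has at most $\varphi(r)$ vertices in every ball of radius $r$. These instances admit a deterministic polynomial-time approximation scheme.

*Proof.* Given $\delta\in(0,1/2)$, put $\eta=(\delta/8\kappa)^2$ and choose $r_0\ge1$ with $\varphi(r_0)\le(1+\eta)^{r_0}$.

**Algorithm.** Start from $x=T(a)$, whose cost is at most $\kappa F^\star$ by (2) and (5). While reoptimizing the coordinates in some ball of radius $r_0$ lowers the cost by more than $\delta F(x)/n$, make that change. Each such subproblem is solved by enumerating at most $2^{\varphi(r_0)}$ supports. After each change, reoptimize $x$ on its support, which keeps its bit length polynomial. There are $O(1+n\delta^{-1}\log\kappa)$ iterations.

**A partition.** Let $x$ be the output, let $x^\star$ be optimal, and put $d=x^\star-x$. Give vertex $i$ the weight $d_i^2$. Repeatedly take a heaviest remaining vertex, and let $B_s$ be the set of remaining vertices within distance $s$ of it. By the choice of $r_0$, there is $s<r_0$ such that $B_{s+1}$ weighs at most $1+\eta$ times $B_s$. Remove $B_{s+1}$ as a cluster, and add $B_{s+1}\setminus B_s$ to a set $Y$.

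At the end, $\|d_Y\|^2\le\eta\|d\|^2$, and every edge between two clusters meets $Y$. Let $Z$ be the part of $Q$ on these edges. It is the difference of two matrices between $0$ and $I$, so $\|Z\|\le1$. Also $\|d\|^2\le2\|x-a\|^2+2\|x^\star-a\|^2\le4\kappa F(x)$. Hence
$$|d^\top Zd|\le2\|d_Y\|\,\|d\|\le8\kappa\sqrt\eta\,F(x)=\delta F(x).$$

**Comparison.** For a cluster $C$, let $d_C$ agree with $d$ on $C$ and vanish elsewhere. Local optimality gives
$$-\delta F(x)\le\sum_C\big(F(x+d_C)-F(x)\big)=F^\star-F(x)-d^\top Zd .$$
Therefore $(1-2\delta)F(x)\le F^\star$. ∎

## 7 Conclusion

Under a bound on the condition number alone, the standard semidefinite relaxation has the best worst-case ratio attainable in polynomial time, unless $\mathrm P=\mathrm{NP}$. Better guarantees require further structure. Bounded degree is not enough, whereas subexponential volume growth is. We do not have a closed form for $\alpha(\kappa)$, and we do not claim that the constant $1/2$ in Theorem 2 is optimal.

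## Appendix A. Omitted proofs

### A.1 Proof of Lemma 1

Let
$$d(\mu,p):=p+\frac{\mu^2(1-p)}{1+(\kappa-1)p}.$$
Minimizing the quadratic in $\tau$ shows that $\min_\tau D(\mu,\tau)=\min_pd(\mu,p)$. With $s=1+(\kappa-1)p\in[1,\kappa]$, we have
$$d(\mu,p)=\frac{s+\mu^2\kappa/s-1-\mu^2}{\kappa-1}.$$
Hence, for $1/\kappa\le\mu^2\le1$,
$$\min_\tau D(\mu,\tau)=\min_pd(\mu,p)=\frac{2|\mu|\sqrt\kappa-1-\mu^2}{\kappa-1}. \tag{9}$$
At $\mu=1$, this equals $d^*:=2/(1+\sqrt\kappa)$.

**(a)** We have $d(\mu,p)\ge\min\{1,\mu^2\}\,d(1,p)\ge\min\{1,\mu^2\}\,d^*$.

**(b)** For any real $w$, consider the average of $\min\{1,(\mu+w)^2\}$ and $\min\{1,(\mu-w)^2\}$. It equals $\mu^2+w^2$ if neither term is truncated, and it is at least $1/2$ otherwise. In both cases it is at least $\mu^2$. The symmetry of $g$ gives $G_t\ge\mu^2$, with equality at $t=0$.

**(c)** By (a), $G_0(\mu,\tau)=\min\{1,\mu^2\}\le D(\mu,\tau)/d^*$ for every type. This gives the upper bound.

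To show $\alpha(\kappa)>1$, take a single type $(1,\tau)$ with $D(1,\tau)=d^*$. Necessarily $\tau>0$. The two quadratics
$$\gamma w^2+1-d^*(1+w)\qquad\text{and}\qquad\gamma w^2+(1+w)^2-d^*(1+w)$$
have discriminant zero. Therefore
$$\gamma w^2+\min\{1,(1+w)^2\}\ge d^*(1+w),$$
with equality at no more than two points. Taking $w=t\tau g$ gives $G_t(1,\tau)>d^*$ for $t>0$, and also $G_0(1,\tau)=1>d^*$. Since $G_t(1,\tau)$ is continuous and coercive in $t$, its infimum exceeds $d^*$.

It remains to prove the lower bound. For $\kappa\ge2$, take a single type with $\mu^2=1/2$ and with $\tau$ optimal in (9). By (b),
$$\alpha(\kappa)\ge\frac{\kappa-1}{2\sqrt{2\kappa}-3}\ge\frac{\kappa-1}{2\sqrt2(\sqrt\kappa-1)}=\frac{1+\sqrt\kappa}{2\sqrt2}.$$
For $\kappa<2$, the last expression is less than one, so the bound already holds. ∎

### A.2 Proof of Lemma 2

Consider 3CNF formulas in which every clause has three distinct variables and every variable occurs five times. In the clause–variable game, one prover receives a random clause and returns one of its seven satisfying assignments. The other receives a random variable of that clause and returns a value. They win if their answers agree.

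By Feige's theorem [23] and Raz's parallel repetition theorem [24], there is a constant $c<1$ for which it is NP-hard to distinguish two cases. Either the formula is satisfiable, or for every $s$ the $s$-fold repeated game has value at most $c^s$.

Choose $s\ge1$ with $c^s\le\zeta$, set $K=4^s$, and choose an integer $J\ge\max\{s,s/\sigma\}$. The vertices of $V$ are the $J$-tuples of clauses. A label gives a satisfying assignment for each position separately, so $R=7^J$. A neighbor of $v$ is obtained by choosing $s$ positions and replacing the clause in each of them by one of its variables. The map $\pi_{vb}$ restricts the assignment accordingly.

The degrees on the two sides are $\binom Js3^s$ and $5^s$, and each label has at most $4^s$ preimages. Two distinct labels of $v$ differ at some position. They can have the same image only if that position is chosen, which has probability $s/J\le\sigma$.

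A satisfying assignment gives value $1$. Conversely, fix the chosen positions and the clauses in all other positions. What remains is the $s$-fold repeated game. So in the second case the value is at most $c^s\le\zeta$. ∎
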